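# INTEGRABLE $SU(2)$-INVARIANT CHAINS WITH ARBITRARY SPINS AND BONDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the integrable nearest-neighbour chains with $su(2)$-invariant bonds, assuming neither equal spins nor translation invariance, and allowing arbitrary one-site terms. A single local conserved quantity of range three or more forces all spins to be equal and all bonds to be identical. The common bond belongs to one of the four known families or is the $G_2$ solution at $S=3$, and the one-site terms generate a symmetry of every bond. The proof holds for all spins and uses no computer algebra. In particular, no choice of isotropic exchange makes a ferrimagnetic, dimerized, random or impurity ring integrable.

## 1. Introduction

Haldane's distinction between integer and half-odd integer spin [1] has drawn attention to many relatives of the Heisenberg antiferromagnet. Among the simplest are the chains

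$$\mathcal H=\sum_j J_j\,\mathbf S_j\cdot\mathbf S_{j+1},\tag{1}$$

in which the couplings $J_j$ or the spin lengths $S_j$ vary with $j$. They describe dimerized and random magnets, ferrimagnets and impurities. Integrable chains with an impurity spin [2] or with alternating spins [3] do exist, but they contain three-site interactions. Can these be avoided by tuning the biquadratic and higher exchange on each bond?

Much is known about uniform chains. Kennedy [4] found four families and one exceptional solution in a numerical search for $S\le6$. Batchelor and Yung identified the underlying Lie algebras [5], showed by computer algebra that the list is complete for $S\le13.5$, and conjectured that it is always complete [6]. Bytsko [7] obtained restrictions valid for every $S$ and explained the exceptional solution.

More recently Hokkyo [8], building on Shiraishi's method [9], gave a three-site test which excludes local conserved quantities of every range. Shiraishi and Yamaguchi [10] used it to show that a uniform isotropic chain has such quantities only if it satisfies Reshetikhin's condition [11]. That condition is now known to be sufficient for integrability [12,13]. The resulting classification in Ref. [10] concerns uniform chains with $S\le13.5$. Uniform anisotropic fields have been treated for $S=1$ [14].

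Here we drop uniformity altogether, along with the bound on the spin. The result is stated in section 2 and reduced to a three-site equation in section 3. In section 4 we show that the spins must be equal, and in section 5 that the bonds are equal and belong to the known list. One-site terms are treated in section 6. We close with some consequences for the chains (1).

## 2. List of Integrable Spin Chains

For two spins $S$, let $P^{(i)}$ be the projector onto total spin $i$ and let $\mathcal P$ be the permutation. The known integrable bonds are [4,6]

$$\begin{aligned}
H_{\rm I}&=\mathcal P,\\
H_{\rm II}&=\left[S+\tfrac12-(-1)^{2S}\right]\mathcal P-(-1)^{2S}(2S+1)P^{(0)},\\
H_{\rm III}&=\sum_{i=1}^{2S}\left(1+\tfrac12+\dots+\tfrac1i\right)P^{(i)},\\
H_{\rm IV}&=P^{(0)},\\
H_{\rm V}&=11P^{(0)}+7\left(P^{(1)}+P^{(5)}\right)-11P^{(3)}-17\left(P^{(2)}+P^{(4)}+P^{(6)}\right)\quad(S=3).
\end{aligned}\tag{2}$$

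Each comes from a regular solution of the Yang-Baxter equation and therefore satisfies Reshetikhin's condition.

We consider a ring of $N\ge7$ sites, or a two-sided infinite chain with bounded spins. Site $j$ carries the irreducible representation $V_j$ of spin $S_j\ge\frac12$, and

$$\mathcal H=\sum_j H_j+\sum_j f_j .\tag{3}$$

Here $H_j$ is any nonzero Hermitian $su(2)$-invariant operator on $V_j\otimes V_{j+1}$, and $f_j$ is any Hermitian operator on $V_j$. Both are taken to be traceless. By Schur's lemma both partial traces of $H_j$ then vanish.

A *$k$-string* at $j$ is an operator on sites $j,\dots,j+k-1$ whose partial trace over either end site vanishes. A quantity of *range $k$* is a sum of strings of length at most $k$ in which some $k$-string is nonzero. Its strings may depend arbitrarily on position, and on the infinite chain the sum is formal. On a ring we always take $k<N/2$, so that strings of length at most $k+1$ on different intervals are independent.

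**Theorem.** *The following statements are equivalent.*

*(a) $\mathcal H$ commutes with a quantity of range $k$ for some $k\ge3$.*

*(b) All spins are equal, and all $H_j$ are copies of one operator, which is one of (2) up to multiplicative and additive constants. Moreover $[f_j+f_{j+1},H_j]=0$ for every $j$.*

*(c) $\mathcal H$ commutes with a quantity of range $k$ for every $k\ge3$.*

That (b) implies (c) is known. Under Reshetikhin's condition, repeated commutation of $\sum H_j$ with the boost $\sum jH_j$ gives conserved quantities of every range, and these carry over to rings [12]. Their strings are built from the $H_j$ by commutators and partial traces, so they commute with $\sum f_j$ as well. Since (c) implies (a), it remains to prove that (a) implies (b).

## 3. Reduction to Three Sites

We follow Hokkyo's strategy [8], in a form which allows unequal site dimensions. The closing symmetry argument is that of Ref. [10]. The traceless operators on a spin $S$ decompose as $sl(V)=T_1\oplus\dots\oplus T_{2S}$, where the multipole $T_l$ has spin $l$ and extreme vectors $(S^\pm)^l$.

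**Lemma 1.** *Let $\mathcal M,\mathcal N$ be nonzero submodules of $sl(V)$.*

*(i) Only scalars commute with $\mathcal M$.*

*(ii) If $\phi\in{\rm End}\,\mathcal M$ and $\psi\in{\rm End}\,\mathcal N$ satisfy $[\phi x,y]=[x,\psi y]$ for all $x\in\mathcal M$, $y\in\mathcal N$, then both are multiplication by the same scalar.*

*Proof.* (i) The commutant is a submodule. If it were larger than $\mathbb C$, some $(S^+)^m$ would commute with some $(S^-)^l$, with $1\le l,m\le2S$. This fails on the highest state if $m\le l$ and on the lowest state otherwise.

(ii) The pairs $(\phi,\psi)$ form an algebra $\mathcal A$ with product $(\phi\phi',\psi'\psi)$, on which $SU(2)$ acts by automorphisms. By (i), $\phi=0$ if and only if $\psi=0$. By (i) and Schur's lemma, the only invariant pairs are the scalars.

If the radical of $\mathcal A$ were nonzero, its last nonzero power would be an invariant ideal of square zero. The images of this ideal in $\mathcal M$ and $\mathcal N$ would be nonzero commuting submodules, contrary to (i). So $\mathcal A$ is semisimple and its derivations are inner.

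Suppose $\mathcal A\ne\mathbb C$. Then $su(2)$ acts through a copy of $sl_2$ inside $\mathcal A$, whose Casimir element is invariant and hence a nonzero scalar. Let $(\phi,\psi)$ be the raising element of this copy. Let $T_l$ and $T_m$ be the highest multipoles in $\mathcal M$ and $\mathcal N$, where by symmetry $m\ge l$.

Put $y=\psi((S^-)^m)$. A highest vector times a lowest vector generates the tensor product of two irreducible modules. Hence $y=0$ would make the whole $sl_2$, and so its Casimir element, vanish on $T_m$. Thus $y\neq0$. Also $y$ commutes with $(S^+)^l$, because $\phi((S^+)^l)$ has weight $l+1$ and must vanish.

Since $y$ has weight $1-m$, it equals $(S^-)^{m-1}(\alpha S^z+\beta)$. Take a basis $v_0,\dots,v_{2S}$ with $S^+v_i=v_{i-1}$. Write $yv_i=y_iv_{i+m-1}$, with $y_i=0$ when $i+m-1>2S$. For the other values of $i$, $y_i$ is a positive number times a fixed affine function of $i$.

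Commutation with $(S^+)^l$ gives $y_i=y_{i-l}$ for $i\ge l$, and $y_i=0$ for $l-m<i<l$. Hence $m=l$ and $y_0=y_l\ne0$. If $l\ge2$ then $y_1=0$, which makes $y_0/y_l$ negative. If $l=1$ then $y$ is a nonzero traceless scalar. Both are impossible. ∎

For $k\ge2$ let $\mathcal F_k$ be the space of families $z=(z_j)$, with $z_j$ a $k$-string at $j$. Define maps $\mathcal F_k\to\mathcal F_{k+1}$ by

$$(Rz)_j=[z_j,H_{j+k-1}],\qquad (Lz)_j=[H_j,z_{j+1}],\qquad\delta=R-L .$$

The maps $R$ and $L$ act on opposite end factors of a string, so they commute. They are injective by Lemma 1(i). For $u,v\in\mathcal F_k$ with $k\ge3$, applying a left inverse of $L$ on the first two sites shows that

$$Ru=Lv\quad\Longrightarrow\quad u=Lz,\quad v=Rz\quad\text{for some }z\in\mathcal F_{k-1}.\tag{4}$$

**Lemma 2.** *(i) The kernel of $\delta$ on $\mathcal F_k$ is spanned by $R^{k-2}H$, where $H=(H_j)$.*

*(ii) If $g\in\mathcal F_k$, $k\ge3$, and $Rg\in\delta\mathcal F_k$, then $g\in\delta\mathcal F_{k-1}$.*

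*Proof.* (i) By (4) it suffices to take $k=2$, where the equation is $[w_j,H_{j+1}]=[H_j,w_{j+1}]$. The bond $H_j$ is a nondegenerate tensor in a product $\mathcal N_j\otimes\mathcal M_{j+1}$ of nonzero submodules. Injectivity of $R$ and $L$, used in the equations for $j$ and $j-1$, places $w_j$ in the same product. We may therefore write $w_j=(1\otimes\phi)H_j$ and $w_{j+1}=(\psi\otimes1)H_{j+1}$, and apply Lemma 1(ii).

(ii) If $Rg=\delta z$ then $R(z-g)=Lz$. By (4), $z-g=Lw$ and $z=Rw$, so $g=\delta w$. ∎

Now assume (a). The strings of length $k+1$ in the commutator show that the leading family $C$ of the conserved quantity satisfies $\delta C=0$. We may thus take $C=R^{k-2}H$. The strings of length $k$ then show that the family

$$\Pi\Big[H_j+\dots+H_{j+k-2}+\sum_i f_i,\;C_j\Big]\tag{5}$$

lies in $\delta\mathcal F_{k-1}$. Here $\Pi$ keeps the part which is traceless on both end sites. Put

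$$G^+_j=\Pi[H_j,[H_j,H_{j+1}]],\quad G^-_j=\Pi[[H_j,H_{j+1}],H_{j+1}],\quad u_j=[f_j+f_{j+1},H_j].$$

When $[a,c]=0$, the Jacobi identity gives $2[b,[a,[b,c]]]=[a,[b,[b,c]]]-[[[a,b],b],c]$. An interior bond $H_{j+m}$, with $0<m<k-2$, therefore contributes

$$\tfrac12\left(L^mR^{k-3-m}G^+-L^{m-1}R^{k-2-m}G^-\right)$$

to (5). The two end bonds contribute $R^{k-3}G^+-L^{k-3}G^-$, and the fields contribute $\sum_{m=0}^{k-2}L^mR^{k-2-m}u$.

Modulo the image of $\delta$ we may replace $L$ by $R$. With $G=G^+-G^-$ the total is then $\frac12(k-1)R^{k-3}(G+2Ru)$. Lemma 2(ii) gives

$$G+2Ru=\delta w\quad\text{for some }w\in\mathcal F_2 .\tag{6}$$

Averaging (6) over $SU(2)$ removes $u$ and makes $w$ invariant. Invariant two-site operators are symmetric matrices in the standard basis. So $G$ is symmetric and the averaged $\delta w$ is antisymmetric, which forces $G=0$. Thus any two consecutive bonds $A$ and $B$, on sites which we label $1,2,3$, satisfy

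$$D\equiv[A+B,[A,B]]=X_{12}-Y_{23}\tag{7}$$

with invariant $X$ and $Y$. In contrast to Reshetikhin's condition, no relation between $X$ and $Y$ is given.

## 4. Exact Search with Unequal Spins

Let the three spins be $p/2$, $q/2$, $r/2$. We realize spin $p/2$ on polynomials in $z$ of degree at most $p$, with $S^+=\partial$ and $S^-=pz-z^2\partial$. Monomials are orthogonal and $\langle z^i,z^i\rangle=1/\binom pi$. Transposes refer to this bilinear form.

Put $x=z_1-z_2$ and $y=z_2-z_3$. For $0\le i\le\min(p,q)$, let $P_i$ project sites $1,2$ onto total spin $\frac12(p+q)-i$. Its highest vector is $x^i$, and its range consists of multiples of $x^i$. Define $Q_i$ likewise on sites $2,3$, and write

$$A=\sum a_iP_i,\quad B=\sum b_iQ_i,\quad X=\sum X_iP_i,\quad Y=\sum Y_iQ_i .$$

By adding constants we take $a_0=b_0=X_0=Y_0=0$. Equation (7) is preserved by the reflection $1\leftrightarrow3$.

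As in Ref. [7], we use the spaces $W_n$ of highest weight vectors of degree $n$. These are the forms of degree $n$ in $x,y$ which obey the degree bounds. Only indices $i\le n$ act on $W_n$, and we need two further facts.

- On $W_n$, the operators $P_n$ and $Q_n$, when they exist, project onto the different lines through $x^n$ and $y^n$. Hence $X_i$ and $Y_i$ for $i\le n$ are determined by $D$ on $W_0,\dots,W_n$.
- If $n\le\min(q,r)$ and $i\le\min(p,n)$, then $P_iy^n\ne0$. Indeed its value at $z_3=0$ is $P_iz_2^n$, and an allowed Clebsch-Gordan coefficient with one highest state never vanishes.

### 4.1. The first nonzero coefficient

Let $b_n=\beta$ be the first nonzero coefficient of $B$. After a reflection, the first nonzero coefficient of $A$ has index at most $n$. Since $D=0$ on $W_m$ for $m<n$, we have $X_i=Y_i=0$ for $i<n$.

Let $e$ be the unit vector along $y^n$. The matrix element of (7) between $P_ie$ and $P_ke$ gives

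$$\beta(a_i-a_k)^2-\beta^2(a_i+a_k)+\big(2\beta^2\langle e,Ae\rangle+Y_n\big)=\delta_{ik}X_i/\langle e,P_ie\rangle .$$

The case $i=k=0$ shows that the large bracket vanishes. Then $i=k<n$ gives $a_i=0$, so that $a_n\neq0$. Finally $(i,k)=(n,0)$ gives $a_n=\beta$.

Thus all bonds of the chain have the same first index $n$ and the same first coefficient, which we scale to $1$. In particular $2S_j\ge n$ for all $j$.

### 4.2. The case $n\ge2$

Choose the middle site to have the largest spin in the chain, and suppose that $q>n$. Work on homogeneous polynomials of degree $n+1$. The ranges of $A,X$ consist of multiples of $x^n$, and those of $B,Y$ of multiples of $y^n$. These two spaces meet only in zero, so (7) gives

$$X+2ABA=A^2B-AB^2 .$$

The left side is symmetric with range in the first space, while the transpose of the right side has range in the second. Hence both sides vanish.

The vectors

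$$v=(z_2-z_1)^n\big((p-n)z_1+(q-n)z_2\big),\qquad v'=(z_2-z_1)^nz_3$$

are fixed by $A$. Since $ABA=-X/2$ does not act on site $3$, we get $\langle v',Bv\rangle=0$. If $r>n$, the matrix element of $A^2B=AB^2$ between $v$ and $y^{n+1}$ gives $b_{n+1}\in\{0,1\}$. So in all cases $B$ acts here as $Q_n$ or as $Q_n+Q_{n+1}$.

Expanding in powers of $z_1$ gives

$$\langle v',Bv\rangle=(q-n)\langle z_2^nz_3,Bz_2^{n+1}\rangle+\frac np\big[n(q-n)-(p-n)\big]\langle z_2^{n-1}z_3,Q_nz_2^n\rangle .$$

Both prefactors are positive. The relevant projectors are onto $y^n$, $y^{n+1}$ and $y^n((q-n)z_2+(r-n)z_3)$. In each of these polynomials the coefficients of $z_3^0$ and $z_3^1$ have opposite signs, where for the last we use $r\le q$ and $n\ge2$. Hence $\langle v',Bv\rangle<0$, a contradiction.

Therefore all spins equal $n/2$, and every bond is $H_{\rm IV}$.

### 4.3. The case $n=1$

Suppose first that $q=1$ and $p>1$. Then $A$ and $B$ are projectors and $Dz_1^2=-2ABAz_1^2$. This contains $z_2z_3$, through the single path $z_1^2\to z_1z_2\to z_1z_3\to z_2z_3$, whereas $(X-Y)z_1^2$ does not. So if one spin is $\frac12$ then all are, and the chain is uniform with bond $H_{\rm I}$.

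From now on all spins are at least $1$. Put $a=a_2$, $b=b_2$ and

$$s=p+q,\qquad \xi=\frac ps,\qquad \sigma=\frac{2(s-1)}s,\qquad\lambda=\frac{(p-1)s}{p(s-2)},$$

$$\mu=\lambda(a-1),\qquad g=\frac{2\lambda(a-\sigma)}{\sigma},\qquad I=\frac{2a\mu}{\sigma}=2\mu+(a-1)g .\tag{8}$$

A prime denotes the replacement of $(p,a)$ by $(r,b)$, and $\kappa=\xi\xi'$.

On $W_1$ we have $Ax=x$, $Ay=-\xi x$, $By=y$ and $Bx=-\xi'y$. This gives $X_1=Y_1=-2\kappa$. On $W_2$ the eigenvectors of $A$ with eigenvalues $a,1,0$ are

$$x^2,\qquad xy+\frac{p-1}{s-2}x^2,\qquad y^2+2\xi xy+\frac{p(p-1)}{s(s-1)}x^2 .$$

Consequently

$$Ax^2=ax^2,\qquad A\,xy=xy-\xi\mu x^2,\qquad Ay^2=-2\xi xy+\xi^2gx^2,\tag{9}$$

and $B$ is given by the mirror formulae.

We first show that

$$Ig'=I'g,\qquad I=I' .\tag{10}$$

On quadratic polynomials put

$$Z=BA^2-B^2A=a(a-1)BP_2-b(b-1)Q_2A .$$

If $w$ and $w'$ lie in the ranges of $P_i$ and $Q_i$, with $i=0$ or $1$, then (7) reduces to $\langle w,Zw'\rangle=0$. The pair $(z_3^2,z_1^2)$ gives $a(a-1)(b-\sigma')=b(b-1)(a-\sigma)$, which is the first relation in (10).

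For the second, let $k_1$ be the coefficient of $z_1z_3$ in $Z(z_1z_2)$. Let $k_2$ and $k_3$ be the coefficients of $z_2z_3$ in $Z(z_1z_3)$ and $Z(z_1z_2)$. The coefficient of $z_1z_3$ in $Z(z_1z_3)$ is zero. The pairs $\big((pz_1+qz_2)z_3,\,z_1(qz_2+rz_3)\big)$ and $(xz_3,\,z_1y)$ give

$$qk_1+rk_2+qk_3=0,\qquad qk_1+pk_2-pk_3=0,$$

so that $qsk_1+ps'k_2=0$. From $P_2(z_1z_2)=-\frac{(p-1)(q-1)}{(s-1)(s-2)}x^2$ and its mirror image we find

$$qsk_1=-2\kappa q(q-1)I,\qquad ps'k_2=2\kappa q(q-1)I'.$$

This proves (10).

Next apply (7) to $x^2$, $y^2$ and $xy$, and compare the coefficients of $xy$. These do not involve $X_2$ or $Y_2$. Using (9) and $I=I'$ we obtain

$$(\zeta-1)(\zeta-2)-2\kappa(g+g')(\zeta-1)+2\kappa^2gg'+\kappa(I-2)=0\qquad(\zeta=a,b),\tag{11}$$

$$a\mu-b\mu'=2\kappa(\mu g'-\mu'g).\tag{12}$$

Since $I=0$ means $a\in\{0,1\}$, either $I$ vanishes on all bonds or it vanishes on none.

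*Suppose $I=0$.* Equation (12) excludes $\{a,b\}=\{0,1\}$. If $a=b=1$, then (11) requires $\kappa gg'=1$, whereas $\kappa gg'=\frac{(p-1)(r-1)}{(s-1)(s'-1)}<1$. Hence $a=b=0$, and (11) becomes

$$(1-2\kappa\lambda)(1-2\kappa\lambda')=\kappa .$$

At a middle site of maximal spin, each of $\kappa$, $\kappa\lambda$, $\kappa\lambda'$ is at most $\frac14$. This forces $\kappa=\frac14$, that is $p=q=r$. The neighbouring spins are then maximal too, so all spins are equal.

*Suppose $I\ne0$.* Then $g=g'$ by (10). If $a\ne b$, equation (11) gives $a+b=3+4\kappa g$, and (12) then gives $I=2g(1+\kappa g)$. In the variable $\theta=\zeta-1-2\kappa g$, equation (11) reads $\theta^2-\theta=2\kappa$. Its roots are $1+h$ and $-h$, with $0<h<1$.

By (8), $\sigma=a\,(I-(a-1)g)/I$. With $\nu=1/(2+2\kappa g)$, the numbers $\sigma,\sigma'$ are therefore, in some order,

$$(1-h)(1+\nu h)\qquad\text{and}\qquad(2+h)\big(1-\nu(1+h)\big).$$

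Both must exceed $1$. The first does so only if $\nu>1$, and then the second is negative.

Hence $a=b$. Now (8) gives $\mu=\mu'$ and $\sigma=\sigma'$, so $p=r$. The spins thus alternate between $p/2$ and $q/2$, and $a$ is the same on every bond.

Put $c=\frac{p(p-1)}{(s-1)(s-2)}$, so that $\kappa g=c(a-\sigma)$ and $\kappa I=ca(a-1)$. Dividing (11) by $2(1-c)$ gives

$$\frac{(s-1)(s-2)}{s^2}\,\frac{q-2}{q-1}+(1-c)(a-\sigma)^2=\tfrac12a(a-1)-2(\sigma-1)(a-\sigma).\tag{13}$$

At fixed $s$ and real $a$, the left side increases strictly with $q$ and the right side is constant. The next triple of sites satisfies (13) with $p$ and $q$ exchanged. Therefore $p=q$.

In both cases all spins have a common value $S=\ell/2$, and $a_2$ is the same on all bonds. For $p=q=\ell$ the roots of (13) are

$$a_2=0\qquad\text{and}\qquad a_2=\frac{2\ell-1}{\ell-1}.\tag{14}$$

These are the values for $H_{\rm I}$ and $H_{\rm III}$ in the normalization $a_0=0$, $a_1=1$.

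## 5. Exact Search with Equal Spins

We now determine the remaining coefficients. Write $[m]_k=m(m-1)\cdots(m-k+1)$, and let $\tau_k$ be the coefficient of $z_1^k$ in $Az_2^k$. Since $A$ commutes with $\partial_1+\partial_2$,

$$Ay^n=\sum_k\binom nk\tau_k\,x^ky^{n-k}\qquad(n\le\ell).\tag{15}$$

The formula for Clebsch-Gordan coefficients with one highest state, followed by summation by parts, gives for $k\ge1$

$$\frac{\tau_k}{[\ell]_k}=\sum_{i=0}^k(-1)^i\binom ki\frac{(2\ell-2i+1)\,a_i}{[2\ell-i+1]_{k+1}}=\sum_{i=0}^{k-1}(-1)^{i}\binom{k-1}i\frac{a_i-a_{i+1}}{[2\ell-i]_k}.\tag{16}$$

**Lemma 3.** *Let $3\le n\le\ell$. Suppose that $(A,B)$ and $(\tilde A,\tilde B)$ both satisfy (7) on $W_0,\dots,W_n$, and that all four bonds have the same coefficients below index $n$. Then*

$$(b_n-\tilde b_n)\,\tau_i\tau_k=(a_n-\tilde a_n)\,\tau_{n-i}\tau_{n-k}\qquad(0<i,k<n).$$

*Proof.* Let $\Lambda$ project $W_n$ onto the orthogonal complement of $x^n$ and $y^n$. The operator $\Lambda(X-Y)\Lambda$ is the same for both pairs. So is every term of $\Lambda D\Lambda$ except those from $ABA$ and $BAB$. Subtraction gives

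$$(b_n-\tilde b_n)\Lambda AQ_nA\Lambda=(a_n-\tilde a_n)\Lambda BP_nB\Lambda .$$

Now use (15), its mirror image, and the independence of the vectors $\Lambda x^ky^{n-k}$ for $0<k<n$. ∎

Take the second pair to be the mirror image of the first. Then $(a_n-b_n)(\tau_1^2+\tau_{n-1}^2)=0$, with $\tau_1=-\frac12$. By induction $a_n=b_n$ for all $n$, so **the bonds are all identical**.

### 5.1. The branch $a_2\ne0$

For $H_{\rm III}$ we have $a_{i+1}-a_i=\ell/(\ell-i)$. The sum (16) is evaluated by noting that the residues of $1/\big((\ell-\zeta)[\zeta]_k[2\ell-\zeta]_k\big)$ add to zero, and that those at $i$ and $2\ell-i$ are equal. The result is

$$\tau_k=\frac{(-1)^k}{2\binom{\ell-1}{k-1}}.\tag{17}$$

Thus $\tau_{n-1}^2\ne\tau_1^2$ for $3\le n\le\ell$. By Lemma 3, a solution which agrees with $H_{\rm III}$ through index $2$ is $H_{\rm III}$.

### 5.2. The branch $a_2=0$

Suppose the bond is not $H_{\rm I}$, and let $n\ge3$ now denote the first index at which it differs from $H_{\rm I}$. The amplitude (19) below, and the special role of $n=3$ and $S=3$, were found for $R$-matrices by Bytsko [7]. We must also exclude compensation by the later coefficients.

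Put $\pi_1=(-1)^n\mathcal P_{12}$ and $\pi_2=(-1)^n\mathcal P_{23}$. After a change of normalization,

$$A=\pi_1+M,\qquad B=\pi_2+M',\qquad M=\sum_{i\ge n}\epsilon_iP_i,\qquad\epsilon\equiv\epsilon_n\ne0,$$

where a prime denotes the mirror image. Let $\hat M=2\pi_1M+M^2$ and $K=\hat M-2\pi_1M\pi_2M$. We expand $D+2(A-B)$ using $M'=\pi_1\pi_2M\pi_2\pi_1$. Equation (7) becomes

$$\begin{aligned}&K\pi_2+\pi_2K^T-K'\pi_1-\pi_1K'^T+\{\hat M,M'\}-\{\hat M',M\}\\&\qquad-2M(\pi_2+M')M+2M'(\pi_1+M)M'=\sum_{i\ge n}\chi_i(P_i-Q_i)\end{aligned}\tag{18}$$

for some constants $\chi_i$. The right side has this form because the left side is odd under reflection and vanishes in degrees below $n$.

Put $t=z_3-z_1$. Each term of (18) has its range among the multiples of one of $x^n,y^n,t^n$, and so does its transpose. Only $K\pi_2$ has range of type $x$ and transposed range of type $t$. Hence $K=0$ in any degree in which these three spaces of multiples are independent.

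They are independent in degree $n$. There $P_n\pi_2P_n=\rho P_n$, and $K=0$ gives

$$\epsilon=\frac2{2\rho-1},\qquad\rho=\frac{(-1)^n[\ell]_n}{[2\ell-n+1]_n}.\tag{19}$$

If $n=\ell$, then $\rho=(-1)^\ell/(\ell+1)$ and the bond is $H_{\rm II}$.

If $4\le n<\ell$, the three spaces are also independent in degree $n+1$. To see this, use the coordinates $x,y,z_2$, and note that the coefficients of $x^2y^{n-1}$ and $x^3y^{n-2}$ in $(x+y)^n(\alpha x+\beta y)$ vanish together only for $\alpha=\beta=0$. Thus $M\pi_2M=\frac12\pi_1\hat M$ in this degree, and it cannot change the power of $z_3$. It follows that

$$\langle x^nz_3,\ \mathcal P_{23}\,x^n(z_1+z_2)\rangle=0 .$$

But the two polynomials share exactly one monomial, $z_1^nz_3$, with coefficients $1$ and $1-n$. This case is therefore impossible.

### 5.3. The exceptional solution

There remains $n=3<\ell$, where $\rho=-\ell/(8\ell-12)$. We examine (18) on $W_m$ for $m=3,4,5$, assuming for the moment that $\epsilon_4=\chi_4=0$.

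Let the columns of $e_x$ be real unit vectors spanning $P_3W_m$ and, when it is nonzero, $P_5W_m$. Let $e_y,e_t$ be the images of $e_x$ under cyclic permutation of the sites. Then $\pi_1$ and $\pi_2$ permute $e_x,e_y,e_t$ as the transpositions fixing $e_x$ and $e_y$ respectively. Hence $\Gamma=e_x^Te_y=e_x^Te_t$ is symmetric. We regard $M,\hat M,\chi$ as diagonal matrices indexed by these columns.

Project out the cyclically invariant vectors on both sides of (18), so that $e_t$ becomes $-e_x-e_y$. The result is

$$e_xUe_x^T-e_yUe_y^T+e_xJe_y^T+e_yJ^Te_x^T=0,$$

$$U=2M(\Gamma-\Gamma M\Gamma)M-2\hat M-\chi,\qquad J=\hat M\Gamma M-M\Gamma\hat M .$$

The projected columns of $e_x$ and $e_y$ are independent. Otherwise Schur's lemma for the two-dimensional representation of the permutation group would give $e_x\alpha=e_y\alpha\ne0$ for some vector $\alpha$. This would be a polynomial of degree at most five divisible by $x^3y^3$. Hence $U=J=0$.

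The case $m=3$ fixes $\chi_3$, after which $U_{33}=0$ reads

$$(\Gamma-\Gamma M\Gamma)_{33}=\rho-\epsilon\rho^2 .\tag{20}$$

By (19), the roots of $\gamma-\epsilon\gamma^2=\rho-\epsilon\rho^2$ are $\rho$ and $-\frac12$.

For $m=4$, the vector $e_x$ is proportional to $x^3(y-t)$, whose cyclic sum is zero. So the projection changes nothing, $\Gamma=-\frac12$, and (20) holds. Thus $\pi_1+\epsilon P_3$ solves (18) on $W_4$ with $\chi_4=0$. For this bond (16) gives

$$\tau_1=\tau_2=-1,\qquad\tau_3=-1+\epsilon\rho,\qquad\tau_4=-1+2\epsilon\rho .\tag{21}$$

Since $\tau_1\tau_2\ne\tau_3\tau_2$, Lemma 3 justifies the assumption $\epsilon_4=\chi_4=0$.

For $m=5$, the diagonal entries of $\Gamma$ are the recoupling coefficients

$$\Gamma_{33}=\rho-\frac{(3\ell-7)(\ell-6)}{4(2\ell-3)(2\ell-7)},\qquad\Gamma_{55}=-\frac{\ell(\ell-1)}{8(2\ell-5)(2\ell-7)}.\tag{22}$$

The first follows from Racah's formula and is evaluated in Ref. [7]. The second, which is present for $\ell\ge5$, is the expression for $\rho$ in (19) at $n=5$. Also $\Gamma_{35}\ne0$, because $P_3y^5\ne0$.

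If $\epsilon_5\ne0$, then $J_{35}=\epsilon\epsilon_5(\epsilon-\epsilon_5)\Gamma_{35}$ forces $\epsilon_5=\epsilon$. The matrix $\Gamma-\epsilon\Gamma^2$ is then diagonal and commutes with the non-diagonal matrix $\Gamma$, so it is scalar. By (20) the eigenvalues of $\Gamma$ are $\rho$ and $-\frac12$. However, (22) gives

$${\rm tr}\,\Gamma-\rho+\tfrac12=\frac{3\ell(3\ell-7)}{8(2\ell-3)(2\ell-5)}\ne0 .$$

Hence $\epsilon_5$ is zero or absent, and $\Gamma_{33}$ equals $\rho$ or $-\frac12$. The second value would require $\ell(3\ell-8)=0$. The first gives $\ell=6$ and $\epsilon=-\frac32$. The bond now agrees through index $5$ with

$$\tfrac1{12}(H_{\rm V}+5)=-\mathcal P-\tfrac32P_3+\tfrac73P_6 .$$

By (21), $\tau_4^2=\frac14\ne\tau_2^2$, so Lemma 3 fixes the last coefficient. The bond is $H_{\rm V}$.

## 6. One-site Terms

We first check that every bond in (2) contains every multipole. Write $\mathcal P=\sum_l\mathcal P_l$ with $\mathcal P_l\in T_l\otimes T_l$, where $T_0$ denotes the scalars. Then $(2S+1)P^{(0)}=\sum_l(-1)^l\mathcal P_l$, which settles the claim for $H_{\rm I}$, $H_{\rm II}$ and $H_{\rm IV}$.

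For the other two bonds, take the expectation value in two spin coherent states at relative angle $\vartheta$. Each $\mathcal P_l$ contributes a nonzero multiple of the Legendre polynomial of degree $l$ in $\cos\vartheta$. By (15) the total is

$$\sum_k(-1)^k\binom\ell k\tau_k\sin^{2k}(\vartheta/2).$$

The $l$th Legendre coefficient of $\sin^{2k}(\vartheta/2)$ is $\frac{(-1)^l(2l+1)\,k!^2}{(k-l)!\,(k+l+1)!}$ for $l\le k$, and zero otherwise. By (17) there is thus no cancellation for $H_{\rm III}$. For $H_{\rm V}$, formula (16) gives $(\tau_1,\dots,\tau_6)=-(12,12,9,6,6,5)$, whence

$$H_{\rm V}={\rm const}-7(\mathcal P_1+\mathcal P_5)-25\mathcal P_3-5(\mathcal P_2+\mathcal P_4+\mathcal P_6).$$

Now return to (6), which with $G=0$ reads $R(w-2u)=Lw$. Lemma 1(ii) applies with $\mathcal M=\mathcal N=sl(V)$, and shows that $w_j-2u_j$ and $w_j$ are both multiples of $H_j$. Hence so is $u_j$. But ${\rm tr}(u_jH_j)=0$, because $u_j$ is a commutator with $H_j$. Therefore $u_j=0$, and the Theorem is proved. ∎

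## 7. Concluding Remarks

The Theorem determines all local conservation laws of the chains (3). Outside case (b), Lemma 2(i) shows that each is a multiple of $\mathcal H$ plus a sum of one-site operators. In case (b) the same lemma allows one new quantity of each range, so the Yang-Baxter charges and the one-site symmetries exhaust them.

For the Heisenberg chains (1) with all $J_j\neq0$, the bond contains only the multipole $T_1$. By section 6, the only integrable case is the uniform spin-$\frac12$ chain. More generally, changing a single bond or a single spin in any of the chains (2), without cutting it, destroys all the higher local charges. Neither isotropic nearest-neighbour exchange nor single-ion anisotropy can restore them. The longer-range terms in the models of Refs. [2,3] are thus unavoidable.

Uniformity does not follow from one triple of sites. For example, spins $(\frac12,S,\frac12)$ with equal Heisenberg couplings satisfy (7) for every $S$. It also depends on isotropy, since the dimerized $XX$ chain is a free-fermion model. When uniformity is assumed from the outset, sections 4 and 5 do not need the coefficients to be real, so the list (2) also contains every non-scalar complex solution of the equations studied in Ref. [6].

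Our argument does not cover quasi-local charges or open ends. An impurity at the end of an open Heisenberg chain can be integrable with nearest-neighbour exchange alone [15], and it would be of interest to classify such ends for each of the bonds (2).
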